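\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ve}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}

\begin{document}
\title[Nearly K\"ahler orbifolds of cohomogeneity two]{Six-dimensional nearly K\"ahler orbifolds\\ of cohomogeneity two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
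Let $M_k$ be the weighted flag orbifold determined by three positive integers $k=(k_1,k_2,k_3)$. We show that every $M_k$ admits a strict nearly K\"ahler structure, invariant under a cohomogeneity two action of $\SU_2\times S^1$, and that it admits two non-isometric ones if the $k_j$ are the sides of a scalene triangle. The structures are given in closed form. Unless $k_1=k_2=k_3$, they are neither locally homogeneous nor twistor spaces. This yields explicit cones of holonomy $\mathrm G_2$ in which singularities of types $A_{k_1-1}$, $A_{k_2-1}$, $A_{k_3-1}$ meet, for arbitrary $k$.
\end{abstract}
\maketitle

\section{Introduction}

An almost Hermitian structure $(g,J)$ is \emph{nearly K\"ahler} (NK) if the tensor $\nabla J$ is skew-symmetric. In dimension six it is \emph{strict} if it is not K\"ahler. Six-dimensional strict NK spaces are among the building blocks in Nagy's structure theorem \cite{Na}. They are Einstein, and they are the links of the cones with holonomy contained in $\mathrm G_2$ \cite{Ba}.

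Compact examples are hard to write down. There are four simply connected homogeneous ones \cite{Bu}. Podest\`a and Spiro \cite{PS1,PS2} determined the possible actions of cohomogeneity one and constructed families of local solutions. Building on their work, Foscolo and Haskins \cite{FH} found two compact inhomogeneous examples. The local theory in cohomogeneity two is due to Madnick \cite{Ma}, and Zhou \cite{Zh} has recently obtained infinitely many such structures on $S^2\times S^4$ by gluing. None of these inhomogeneous metrics is given by a formula. Among compact orbifolds, the classical explicit examples are the finite quotients of the homogeneous spaces and the twistor spaces of self-dual Einstein orbifolds, such as those of \cite{GL}.

Orbifold links are required in the applications of $\mathrm G_2$-cones to M-theory, where a singularity of type $A_{k-1}$ represents $k$ coincident D6-branes. Atiyah and Witten \cite{AtW} observed that the cones over $\bC P^3$ and $\SU_3/T^2$ carry circle actions with quotient $\bR^6$, whose fixed sets are two and three $3$-planes, respectively. One would like to have $\mathrm G_2$-cones in which these planes occur with arbitrary multiplicities. The closest earlier results known to us are the following.
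\begin{itemize}
\item[a)] For two planes, Acharya and Witten \cite{AW} predicted NK structures on the weighted projective spaces $\bC P^3_{p,p,q,q}$; see also \cite{ABS}. Their existence for $p/q$ close to $1$ is announced in \cite{Zh}.
\item[b)] For three planes, twistor spaces of weighted projective planes realize some triples with two equal multiplicities; see \cite{GL,AtW}. Cones with more general multiplicities are discussed, without metrics, in \cite{BB}.
\end{itemize}

In this paper we solve the problem of three planes for all multiplicities. Let $k=(k_1,k_2,k_3)$ be positive integers with no common divisor, and put
\begin{gather*}
\St=\Big\{(z_1,z_2,z_3)\in(\bC^2)^3:\ \sum z_jz_j^*=I\Big\}\cong\SU_3,\\
T_k=\{t\in T^3:\ t_1^{k_1}t_2^{k_2}t_3^{k_3}=1\},\qquad M_k=\St/T_k,
\end{gather*}
where $T^3$ acts by $z_j\mapsto t_jz_j$. (A common divisor would only produce a cyclic quotient.) We call $M_k$ a \emph{weighted flag orbifold}, since $M_{(1,1,1)}=\SU_3/T^2$. It is compact, with trivial orbifold fundamental group and $b_2=2$. It is smooth away from the three $2$-spheres $S_j=\{z_j=0\}$, along which it is modelled on $\bR^2\times\bR^4/\bZ_{k_j}$. The group $G=\SU_2\times S^1$, with $S^1=T^3/T_k$, acts on it with cohomogeneity two.

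\begin{theo}\label{main}
Let $k$ be as above, and normalize the scalar curvature to be $30$.
\begin{itemize}
\item[1)] If the largest of the $k_j$ occurs only once, then $M_k$ admits a $G$-invariant strict NK structure $(g_+,J_+)$ for which each $S_j$ has constant curvature less than $4$.
\item[2)] If the smallest of the $k_j$ occurs only once, and each $k_j$ is less than the sum of the other two, then $M_k$ admits a $G$-invariant strict NK structure $(g_-,J_-)$ for which each $S_j$ has constant curvature greater than $4$.
\item[3)] On the set of principal orbits, these structures are expressed by trigonometric and hyperbolic functions, respectively. They are not locally homogeneous, they are not twistor spaces of self-dual Einstein orbifolds, and their cones have holonomy equal to $\mathrm G_2$. When both exist, they are not isometric.
\end{itemize}
In particular, every weighted flag orbifold admits a strict NK structure.
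\end{theo}

The last claim holds because every $k\neq(1,1,1)$ falls under (1) or (2). The quotient of the cone by $S^1$ is $\bR^6$, and the fixed set consists of three $3$-planes carrying the singularities $A_{k_j-1}$. We stress that the new examples are orbifolds: the only smooth $M_k$ is the flag manifold.

The proof involves no perturbation argument. We reduce the NK equations to a system for three eigenfields of the operator $\curl$ on a $3$-manifold, and we solve it in terms of a binary cubic and its covariants. The form of the metric on the orbit space was suggested by the Gelfand--Tsetlin variables on $\SU_3/T^2$ and by the separable metrics of Pleba\'nski--Demia\'nski type (see \cite{ACG}). As in \cite{PS2}, we cross the singular orbits by extending only the K\"ahler form and then using Hitchin's stable forms.

The paper is organized as follows. In \S2 we collect some facts on NK structures and on $M_k$. In \S3 we derive the differential system, and in \S4 we solve it. In \S5 we extend the solutions over the singular orbits, and in \S6 we prove Theorem \ref{main}.

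Throughout, $(i,j,l)$ is a cyclic permutation of the three indices in use, and $1$-forms on a Riemannian manifold are identified with vector fields.

\section{Preliminaries}

\subsection{Stable $3$-forms and NK structures}
An $\SU_3$-structure is a triple of forms which, in a suitable coframe at each point, is given by
\begin{equation}\label{su3}
\omega=\sum_{r=1}^3 \xi_r\wedge \xi'_r,\qquad \psi^++i\psi^-=\bigwedge_{r=1}^3(\xi_r+i\xi'_r).
\end{equation}
The strict NK structures of scalar curvature $30$ correspond to the $\SU_3$-structures satisfying (see \cite{RC,Hi})
\begin{equation}\label{NK}
d\omega=3\psi^+,\qquad d\psi^-=-2\,\omega\wedge\omega .
\end{equation}

\begin{lem}\label{dense}
Let $\omega$ be a smooth non-degenerate $2$-form on a six-dimensional orbifold. If $\omega$ belongs to a solution of \eqref{NK} on a dense open set, then this solution extends smoothly to the whole orbifold.
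\end{lem}
\begin{proof}
Compute Hitchin's quartic invariant \cite{Hi} of $\frac13d\omega$ with respect to the volume form $\omega^3$. It is a fixed negative constant on the dense set, hence everywhere. So $\frac13d\omega$ is stable, and it determines a smooth extension of $J$ and $\psi^-$. The tensor $\omega(\cdot,J\cdot)$ is non-degenerate. By continuity it is symmetric and semidefinite, so it is a metric.
\end{proof}

\subsection{The action of $\SU_2\times S^1$ on $M_k$}
Smooth forms on $M_k$ are the same as smooth $T_k$-basic forms on $\St$. Let $\delta_l=\det(z_i,z_j)$. Adding the row $(\bar\delta_1,\bar\delta_2,\bar\delta_3)$ to the matrix $(z_1,z_2,z_3)$ identifies $\St$ with $\SU_3$. Hence
$$p_j:=|\delta_j|^2=1-|z_j|^2,\qquad p_1+p_2+p_3=1 .$$
Let $y_j\in\bR\times\bC=\bR^3$ be the image of $z_j$ under the Hopf map $(z',z'')\mapsto(|z'|^2-|z''|^2,2\bar z'z'')$. Then $\sum y_j=0$ and $|y_j|=1-p_j$, and Heron's formula gives $|y_2\times y_3|^2=4p_1p_2p_3$.

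Thus $M_k/S^1\cong S^5$ is the space of triangles of perimeter $2$ in $\bR^3$, on which $\SU_2$ acts by rotations, and $M_k/G$ is the simplex
$$\Sigma=\Big\{p_j\ge0,\ \sum p_j=1\Big\}.$$
On the side $p_l=0$, the vectors $y_i,y_j$ are non-negative multiples of the unit vector $-y_l$. The spheres $S_j$ lie over the vertices and form the fixed set of $S^1$.

On the preimage $M^\circ$ of the interior of $\Sigma$ we consider the orthonormal frame
\begin{equation}\label{frame}
\bn_2=\frac{y_2-y_3}{|y_2-y_3|},\qquad \bn_3=\pm\frac{y_2\times y_3}{|y_2\times y_3|},\qquad \bn_1=\bn_2\times\bn_3 .
\end{equation}
The sign will be chosen in \S5. Note that $\bn_2$ is real analytic on $M_k$ except over the midpoint of the side $p_1=0$. We set
$$\s_i=\langle\bn_l,d\bn_j\rangle,\qquad m_l=\tfrac12(k_i+k_j-k_l),\qquad \rho=\sum_l m_l\,d\arg\delta_l .$$
Since $m_i+m_j=k_l$, the form $\rho$ descends to $M^\circ$ and takes the value $1$ on the generator of $S^1$. These four forms are $G$-invariant, and
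\begin{equation}\label{MC}
d\rho=0,\qquad d\s_i=-\s_j\wedge\s_l .
\end{equation}

\begin{lem}\label{smoothforms}
Let $V\geq 0$ be a function on $\Sigma$ such that $V^2/(p_1p_2p_3)$ is smooth and positive.
\begin{itemize}
\item[i)] The form $\rho\wedge\s_1\wedge\s_2\wedge\s_3\wedge dp_1\wedge dp_2$ extends to a volume form on $M_k$.
\item[ii)] Where $\bn_2$ is smooth, so are $V\s_1$, $V\s_3$, $V^2\s_2$, $\s_1\wedge\s_3$ and $VdV\wedge\s_2$.
\item[iii)] Near a point over the open side $p_l=0$ at which $\bn_2$ is smooth, the form $\s_2+\nu\,d\arg\delta_l$ is smooth. Here $\nu=\pm1$ is the value of $\langle\bn_2,y_l\rangle$ on that side.
\end{itemize}
Claims (ii) and (iii) also hold if $\bn_2$ is replaced by $\pm y_1/|y_1|$ in \eqref{frame}.
\end{lem}
\begin{proof}
The Haar measure of $\SU_3$ projects to a multiple of the Lebesgue measure of $\Sigma$. So the form in (i) is a constant multiple of the contraction of the Haar volume form with two generators of $T_k$, which acts almost freely.

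For (ii), observe that $V\bn_3$ and $V\bn_1$ are smooth, and that
$$V\s_1=\langle V\bn_3,d\bn_2\rangle,\quad V\s_3=-\langle V\bn_1,d\bn_2\rangle,\quad V^2\s_2=\langle V\bn_1,d(V\bn_3)\rangle .$$
Up to sign, $\s_1\wedge\s_3$ is the pull-back by $\bn_2$ of the area form of $S^2$. The last form in (ii) is then obtained from $d(V^2\s_2)$.

For (iii), the vectors $-\nu\bn_2$ and $y_i/|y_i|$ differ by a rotation about $\bn_3$ whose angle is $V$ times a smooth function. By (ii), this rotation changes $\s_2$ by a smooth form. So we may assume that $\bn_2=y_i/|y_i|$ and $\nu=-1$. Modulo smooth forms, $\s_2$ is then the differential of the angle of $y_j$ around $y_i$, measured in any smooth frame. In the special unitary basis in which $z_i=(|z_i|,0)$, we have $z_j=(z',\delta_l/|z_i|)$ with $z'\ne0$. The angle is therefore $\arg\delta_l-\arg z'$.
\end{proof}

\section{The equations}

Let $(D,h)$ be an oriented Riemannian surface, with area form $\vol$ and Hodge star $\star$. Given a function $\ell>0$ and a $1$-form $A$ on $D$, we consider the $3$-manifold $L=D\times\bR$ with the metric
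$$h+\ell^2\Theta^2,\qquad\Theta=ds+A .$$
It is oriented by $\vol_L=\ell\,\Theta\wedge\vol$. We denote its Hodge star by $*$, so that $\curl=*d$, and we put $U=\partial/\partial s$.

Let $e_0$ be a real $1$-form and $\be=e_1+ie_2$ a complex $1$-form on $L$ with
$$\mathcal L_Ue_0=0,\qquad\mathcal L_U\be=i\be,\qquad V:=e_0(U)>0 .$$
The system that we shall solve is
\begin{equation}\label{system}
\begin{gathered}
\curl e_0=3e_0,\qquad \curl\be=3\be,\qquad \curl(e_0\times\be)=4\,e_0\times\be,\\
\langle e_0,e_1\times e_2\rangle=V/3 .
\end{gathered}
\end{equation}

Identify $D$ with the interior of $\Sigma$ by any diffeomorphism, and let $\s_0=c\rho$ for a constant $c\ne0$. Given a form $\phi$ on $L$, we denote by $\wh\phi$ the form on $M^\circ$ obtained by evaluating its coefficients at $s=0$ and replacing $ds$ by $\s_3$.

\begin{prop}\label{reduction}
If \eqref{system} holds, then
\begin{equation}\label{omega}
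\omega=\s_0\wedge\wh e_0+\s_1\wedge\wh e_1+\s_2\wedge\wh e_2
\end{equation}
is the K\"ahler form of a $G$-invariant solution of \eqref{NK} on $M^\circ$. At each point, the generator of the rotations about $\bn_3$ has length $\ell$.
\end{prop}
\begin{proof}
In this proof $i,j,l$ range over $0,1,2$. Let $e_i'=e_j\times e_l$. By \eqref{system}, all $e_i$ and $e_i'$ are divergence free, and $\curl e_i'=4e_i'$ for $i=1,2$. Moreover
$$\sum e_i\times e_i'=0,\qquad\sum e_i\otimes e_i'=\tfrac V3\,\mathrm{Id}.$$

We first show that $Y:=\curl e_0'-4e_0'$ equals $-U$. The divergence of the first identity gives $3V-4V-\langle e_0,Y\rangle=0$, that is, $\langle e_0,Y+U\rangle=0$. The two divergences of the second identity give $\sum\nabla_{e_i}e_i'=\sum\nabla_{e_i'}e_i=\frac13dV$. Hence
$$dV=d\sum\langle e_i,e_i'\rangle=\tfrac23dV+\sum(e_i\times\curl e_i'+e_i'\times\curl e_i)=\tfrac23dV+e_0\times Y .$$
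On the other hand, $\mathcal L_Ue_0=0$ means that $dV=-3e_0\times U$. So $e_0\times(Y+U)=0$ as well, and $Y=-U$.

Now expand the $e_i$ in a positive orthonormal coframe of $L$, and call $\xi'_r$ the corresponding forms on $M^\circ$. Then \eqref{omega} takes the form \eqref{su3}, with
$$\psi^+=\tfrac V3\,\s_0\wedge\s_1\wedge\s_2-\sum\s_i\wedge\wh{*e_i},\qquad
\psi^-=\sum\s_j\wedge\s_l\wedge\wh{e_i'}-\wh{\vol_L}.$$
By \eqref{MC}, for any form $\phi$ on $L$ we have
$$d\wh\phi=\wh{d\phi}-\s_3\wedge\wh{\mathcal L_U\phi}-\s_1\wedge\s_2\wedge\wh{\imath_U\phi}.$$
Since $e_1+ie_2$ and $e_1'+ie_2'$ have weight one under $U$, the terms with $\mathcal L_U$ cancel those coming from $d\s_1$ and $d\s_2$. We obtain
\begin{align*}
d\omega&=V\s_0\wedge\s_1\wedge\s_2-\sum\s_i\wedge\wh{de_i}=3\psi^+,\\
d\psi^-&=\sum\s_j\wedge\s_l\wedge\wh{de_i'}+\s_1\wedge\s_2\wedge\wh{\imath_U\vol_L}\\
&=4\sum\s_j\wedge\s_l\wedge\wh e_j\wedge\wh e_l=-2\,\omega\wedge\omega .
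\end{align*}
Finally, the generator of the rotations about $\bn_3$ is annihilated by $\s_0,\s_1,\s_2$ and has $\s_3=1$. So its length is $|U|=\ell$.
\end{proof}

To shorten the verification of \eqref{system}, consider a form $e=e^{is}(p\,\Theta+H)$, where $p$ is a complex function and $H$ a complex $1$-form on $D$. From $*e=e^{is}(p\,\vol/\ell-\ell\,\Theta\wedge\star H)$ we see that $\imath_U(de-\mu*e)=0$ if and only if
\begin{equation}\label{vertical}
dp-ipA=iH+\mu\ell\star H .
\end{equation}
We also have
\begin{equation}\label{divergence}
d*e=e^{is}\,\Theta\wedge\big(ip\,\vol/\ell+d(\ell\star H)-i\ell A\wedge\star H\big).
\end{equation}

\begin{lem}\label{half}
Assume that $\curl e_0=3e_0$, that $\be$ satisfies \eqref{vertical} with $\mu=3$, and that $e_0\times\be$ satisfies \eqref{vertical} with $\mu=4$. If for both forms the bracket in \eqref{divergence} has zero real part, then the first three equations of \eqref{system} hold.
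\end{lem}
\begin{proof}
If $e$ satisfies \eqref{vertical}, Cartan's formula gives $i(de-\mu*e)=-\mu\,\imath_Ud*e$. This means that $\curl e-\mu e=i\mu(\dv e)U$. Therefore
$$\dv(e_0\times\be)=\langle\be,\curl e_0\rangle-\langle e_0,\curl\be\rangle=-3iV\dv\be .$$
By hypothesis both divergences are purely imaginary at $s=0$. So both vanish.
\end{proof}

\section{The solutions of the differential system}

\subsection{The cubic and the metric}\label{data}
Fix $\ve=\pm1$. Let $(\sn,\cs)$ stand for $(\sin,\cos)$ if $\ve=1$, and for $(\sinh,\cosh)$ if $\ve=-1$. Choose numbers $\theta_2<\theta_1<\theta_3$, and put $a=\theta_1-\theta_2$ and $b=\theta_3-\theta_1$. If $\ve=1$ we assume that
\begin{equation}\label{range}
2a+b<\pi,\qquad a+2b<\pi .
\end{equation}
Our surface is the rectangle
$$D=\{(u,v):\ \theta_2<u-v<\theta_1<u+v<\theta_3\}.$$
On it we use the functions and the closed $1$-form
$$t=\frac{\sn v}{\cs v},\qquad x=t^2,\qquad n=\frac1{\cs v}=\sqrt{1+\ve x},\qquad\tau=\frac{dv}t .$$
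Then $dt=n^2t\,\tau$ and $dn=\ve xn\,\tau$. Any function $\phi(u,x)$ has $d\phi=\phi_u\,du+2xn^2\phi_x\,\tau$.

Consider the cubic polynomial, with coefficients depending on $u$,
$$F(T)=f_0+f_1T+f_2T^2+f_3T^3:=-\prod_{j=1}^3\big(\sn(u-\theta_j)+T\cs(u-\theta_j)\big).$$
Its discriminant is the constant $w^2$, where $w=\sn a\,\sn b\,\sn(a+b)>0$. Its coefficients satisfy
\begin{equation}\label{ode}
f_0'=f_1,\qquad f_1'=2f_2-3\ve f_0,\qquad f_2'=3f_3-2\ve f_1,\qquad f_3'=-\ve f_2 .
\end{equation}
We have $F(t)>0>F(-t)$ on $D$. Moreover $f_3<0$ on the closure of $D$; for $\ve=1$ this follows from \eqref{range}. Let
$$E=f_0+xf_2,\qquad O=f_1+xf_3,\qquad V=\sqrt{-F(t)F(-t)}=\sqrt{xO^2-E^2}.$$
We orient $D$ by $dv\wedge du$ and define
\begin{equation}\label{metric}
h=-\frac{f_3\,t\,n^4}{2}\left(\frac{(du+dv)^2}{F(t)}-\frac{(du-dv)^2}{F(-t)}\right),\qquad\ell=\frac n2,\qquad A=n\star\tau .
\end{equation}
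The operator $S:=V\star$ on $1$-forms satisfies $S^2=-V^2$, and
\begin{equation}\label{S}
S\,du=E\,du-xO\,\tau,\qquad S\tau=O\,du-E\,\tau,\qquad\vol=\frac{f_3\,x\,n^4}{V}\,du\wedge\tau .
\end{equation}

We shall need the following three $1$-forms and one function:
\begin{align*}
\eta&=(f_1+3xf_3)\,du-2xf_2\,\tau, &\zeta&=(3f_0+xf_2)\,du-2xf_1\,\tau,\\
\gamma&=(3f_0-xf_2)\,du-x(f_1-3xf_3)\,\tau, & R&=-f_0f_2+x(f_2^2-f_1f_3)-3x^2f_3^2 .
\end{align*}
Let $C=f_0f_1+x(3f_0f_3-f_1f_2)+x^2f_2f_3$. From \eqref{S} we get
\begin{equation}\label{Seta}
\begin{aligned}
S\eta&=C\,du-x(V^2)_x\,\tau,\\
S\gamma&=\big(3f_0^2+x(2f_0f_2-f_1^2)+x^2(2f_1f_3-f_2^2)+3x^3f_3^2\big)du-2xC\,\tau .
\end{aligned}
\end{equation}
By \eqref{ode} we have $(V^2)_u=-2n^2C$. Therefore
\begin{equation}\label{dV}
V\,dV=-n^2S\eta,\qquad\text{that is,}\qquad dV=-n^2\star\eta .
\end{equation}

\subsection{The three eigenfields}
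For real functions $P,B$ and real $1$-forms $\alpha,\beta$ on $D$ we write
$$[P,B,\alpha,\beta]:=e^{is}\big((P+iVB)\,\Theta-i\alpha-\star\beta\big).$$
We also put
$$B_0=f_2+3\ve f_0,\qquad\alpha_0=f_3\zeta+\ve f_0\eta,\qquad\beta_0=-n^2f_3\gamma-\ve S\eta .$$

\begin{theo}\label{solution}
The forms
$$e_0=V\Theta-\frac{2n}3\eta,\qquad \be=\frac1{4wt}\,\big[\,n^2R+3\ve V^2,\ nB_0,\ 2n^2\alpha_0,\ 2n\beta_0\,\big]$$
solve the system \eqref{system}.
\end{theo}
\begin{proof}
Only the last equation of \eqref{system} depends on the normalization of $\be$, so we work with $\be^\sharp=4w\be$. By \eqref{S} and \eqref{dV}, for a form $[P,B,\alpha,\beta]$ the real and imaginary parts of \eqref{vertical} are
\begin{align}
dP+nB\,S\tau&=\alpha+\mu\ell\beta,\label{V1}\\
n^2B\eta+S\,dB+nP\tau&=\beta+\mu\ell\alpha .\label{V2}
\end{align}
The real part of the bracket in \eqref{divergence} vanishes if and only if
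\begin{equation}\label{V3}
d(\ell\beta)-\ell n\,\tau\wedge\alpha=2xn^3f_3B\,du\wedge\tau .
\end{equation}

\smallskip\noindent\emph{Step 1: the form $e_0$.}
The equation $\curl e_0=3e_0$ consists of \eqref{dV} and of
$$d\big(VA-\tfrac{2n}3\eta\big)=dV\wedge A+3V\vol/\ell .$$
Here $VA-\frac{2n}3\eta=\frac n3\big((f_1-3xf_3)du-(3f_0-xf_2)\tau\big)$. By \eqref{ode}, its differential is $n^3(3xf_3-f_1)\,du\wedge\tau$. The two terms on the right are $-n^3(f_1+3xf_3)\,du\wedge\tau$ and $6n^3xf_3\,du\wedge\tau$, so the equation holds.

\smallskip\noindent\emph{Step 2: the form $\be^\sharp$, with $\mu=3$.}
After division by $n^2/t$ and use of \eqref{dV}, equation \eqref{V1} becomes
$$dR+(\ve x-1)R\,\tau-3\ve(V^2\tau+S\eta)+B_0S\tau=2\alpha_0-3n^2f_3\gamma .$$
Expanding with \eqref{ode}, \eqref{S} and \eqref{Seta}, both sides are equal to
\begin{multline*}
\big(f_3(5xf_2-3f_0)+\ve(2f_0f_1-3xf_0f_3+3x^2f_2f_3)\big)du\\
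-x\big(f_3(f_1+9xf_3)+\ve(4f_0f_2-3xf_1f_3+9x^2f_3^2)\big)\tau .
\end{multline*}
After division by $n/t$, equation \eqref{V2} becomes
$$n^2f_2\eta+S(dB_0-B_0\tau+2\ve\eta)+(n^2R+3\ve V^2)\tau=n^2f_3(3\zeta-2\gamma).$$
Here $dB_0=(3f_3+\ve f_1)du$, and both sides are equal to
$$n^2f_3\big((3f_0+5xf_2)du-x(4f_1+6xf_3)\tau\big).$$
For \eqref{V3}, note that $n^2\beta_0=-n^4f_3\gamma+\ve VdV$ and $d\gamma=\ve x(3f_0-xf_2)du\wedge\tau$. So the left side is $(n^4/t)\,du\wedge\tau$ times
$$-\ve C-\ve xf_2(f_1-3xf_3)-(1-2\ve x)f_3(3f_0-xf_2)+f_3(3f_0+xf_2)+\ve f_0(f_1+3xf_3).$$
This sum is $2xf_3B_0$, as required.

\smallskip\noindent\emph{Step 3: the cross product.}
In general $e_0\times[P,B,\alpha,\beta]=[P',B',\alpha',\beta']$, where
\begin{equation}\label{cross}
\begin{gathered}
(P'+iVB')\,\vol=-\tfrac{n^2}3(i\alpha+\star\beta)\wedge\eta,\\
\ell\alpha'=S\big(\alpha-\tfrac{2n}3B\eta\big),\qquad \ell\beta'=S\beta-\tfrac{2n}3P\eta .
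\end{gathered}
\end{equation}
The coefficients of the Hessian of $F$ are
$$q_0=f_1^2-3f_0f_2,\qquad q_1=f_1f_2-9f_0f_3,\qquad q_2=f_2^2-3f_1f_3 .$$
They satisfy $f_2q_0-f_1q_1+3f_0q_2=0$ and $3f_3q_0-f_2q_1+f_1q_2=0$. Let
\begin{gather*}
Q=q_0-xq_2,\qquad N=f_0q_1+x(f_3q_0-f_1q_2),\\
K=f_0q_0-2xf_0q_2+x^2(f_2q_2-f_3q_1).
\end{gather*}
From \eqref{S}, \eqref{Seta} and the two relations above we obtain
\begin{equation}\label{table}
\begin{aligned}
&\zeta\wedge\eta=2xQ\,du\wedge\tau,\qquad S\gamma\wedge\eta=2xK\,du\wedge\tau,\\
&\alpha_1:=S(3f_3\zeta-f_2\eta)=-S(q_1du-2xq_2\tau)\\
&\phantom{\alpha_1:}=-(N+2xf_3Q)\,du-(K-QE)\,\tau,\\
&\beta_1:=-3f_3S\gamma-R\eta=N\,du+xK_x\,\tau .
\end{aligned}
\end{equation}
When $\be^\sharp$ is inserted in \eqref{cross}, the terms containing $\ve$ explicitly cancel, and
$$e_0\times\be^\sharp=\frac4{3t}\,\big[\,nK,\ -Q,\ n\alpha_1,\ n^2\beta_1\,\big].$$

\smallskip\noindent\emph{Step 4: the form $e_0\times\be^\sharp$, with $\mu=4$.}
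By \eqref{ode},
\begin{equation}\label{derivs}
dQ=n^2(q_1du-2xq_2\tau),\qquad K_u=(1+2\ve x)N+(f_1-xf_3)Q .
\end{equation}
In particular $S\,dQ=-n^2\alpha_1$. Equations \eqref{V1}--\eqref{V3} become
\begin{gather*}
dK-K\tau-Q\,S\tau=\alpha_1+2n^2\beta_1,\qquad Q(S\tau-\eta)+K\tau=\alpha_1+\beta_1,\\
d\beta_1+(2\ve x-1)\,\tau\wedge\beta_1-\tau\wedge\alpha_1=-4xf_3Q\,du\wedge\tau .
\end{gather*}
The first is immediate from \eqref{table} and \eqref{derivs}. The second reduces to $2K-xK_x=2f_0Q$, which is clear from the definition of $K$. In the third, the coefficient of the left side is
$$xK_{ux}-2xn^2N_x-2\ve xN-2xf_3Q=-x\big(N_x+(f_1-xf_3)q_2+3f_3Q\big)=-4xf_3Q .$$
By Lemma \ref{half}, the first three equations of \eqref{system} hold.

\smallskip\noindent\emph{Step 5: the determinant.}
In the notation of \eqref{cross}, at $s=0$ we have
$$\langle\operatorname{Im}\be^\sharp,\operatorname{Re}(e_0\times\be^\sharp)\rangle=\frac{VBP'}{\ell^2}-\frac{\alpha\wedge\beta'}{\vol}
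=\frac{8V}{3x}\big(2f_2K-(3f_0+xf_2)K_x-2f_1N\big),$$
where we used $\eta\wedge\beta_1=6xf_3K\,du\wedge\tau$. The last bracket equals
$$2x\,\big(f_1^2f_2^2+18f_0f_1f_2f_3-4f_0f_2^3-4f_1^3f_3-27f_0^2f_3^2\big)=2xw^2 .$$
Dividing by $16w^2$ gives $\langle e_0,e_1\times e_2\rangle=V/3$.
\end{proof}

\section{Extension over the singular orbits}

Let $\Delta$ be the closure of $D$ in the $(u,x)$-plane. The two sides $u\pm v=\theta_1$ of the rectangle join into one analytic arc, which touches $\{x=0\}$ at the point $o=(\theta_1,0)$. So $\Delta$ is a curvilinear triangle, with one side for each $\theta_l$. The sides meet transversally, $V^2$ vanishes simply on each of them, and $x>0$ on $\Delta\setminus\{o\}$. At $o$ we have $E=0$ and $O=f_1\ne0$, so that $(nE,V^2)$ are coordinates on $\Delta$ near $o$.

\subsection{The behaviour along the sides}
Near a point of an open side, we double $\Delta$ by allowing the coordinate $V$ to take both signs. This extends $L$ to a manifold $\wt L$. Near $o$ we also need to change the coordinate $s$. Put
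$$Z=nE-iV=|Z|e^{i\chi},\qquad W=\sqrt{O^2+\ve E^2},$$
so that $|Z|=tW$, and use $s+\chi$ in place of $s$. In \eqref{vertical}, this replaces $A,p,H$ by $A-d\chi$, $e^{-i\chi}p$, $e^{-i\chi}H$.

\begin{lem}\label{double}
The metric and the forms $e_0,e_1,e_2$ extend smoothly to $\wt L$. The involution $(V,s)\mapsto(-V,-s)$ is an isometry which preserves $e_0$ and $e_2$ and changes the sign of $e_1$.
\end{lem}
\begin{proof}
By \eqref{S}, the operator $S$ is smooth on $\Delta$ in the basis $du,dx$. The area form $\vol=f_3n^2\,du\wedge dx/(2V)$ is smooth and nowhere zero on the double. For smooth $1$-forms $\phi,\phi'$ on $\Delta$ we have
$$\langle\phi,\phi'\rangle=\frac{\phi\wedge S\phi'}{V\vol},\qquad\langle\phi,dV\rangle=\frac{n^2\phi\wedge\eta}{\vol},\qquad|dV|^2=\frac{n^2d(V^2)\wedge\eta}{2V\vol}.$$
Hence $h$ is a smooth metric on the double, even in $V$, and $\star\phi$ is smooth and odd. Away from $o$, the lemma now follows from the explicit formulas.

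Near $o$, consider the form
$$V(A-d\chi)=nS\tau+\frac{nE\,VdV-V^2d(nE)}{xW^2}.$$
It has at most a simple pole along $x=0$. On that line $n=1$, $V^2=-E^2$, $VdV=\frac12O^2dx-E\,dE$ and $d(nE)=dE+\frac\ve2E\,dx$. So the coefficient of $1/x$ is $-\frac12E\,dx+\frac12E\,dx=0$, and the form is smooth on $\Delta$. Its pull-back to the side vanishes away from $o$, hence everywhere. It follows that $A-d\chi$ is smooth and odd on the double. This settles the metric and $e_0$.

Next, $n^2R+3\ve V^2+n^2B_0E$ is a polynomial in $x$ vanishing at $x=0$. Write it as $xR_1$. The coefficient $p$ of $\be$ then satisfies $4wp=tR_1-nB_0Z/t$, and therefore
$$4w\,e^{-i\chi}p=R_1\overline Z/W-nB_0W .$$
This function is smooth, with even real part and odd imaginary part. Since $3\ell=\frac32$ at $o$, the operator $i+3\ell\star$ is invertible there. So \eqref{vertical} shows that $e^{-i\chi}H$ is smooth and has the required parity.
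\end{proof}

Along the fixed curve $\Gamma=\{V=s=0\}$ of the involution, $e_0$ and $e_2$ are tangent to $\Gamma$. Also $e_0\neq0$ there, because $dV=-3e_0\times U$. Hence $e_2=\kappa e_0$ on $\Gamma$, for some function $\kappa$.

\begin{lem}\label{labels}
With the original coordinate $s$, on the side $u\pm v=\theta_l$ of the rectangle we have
$$\kappa=\pm\frac{3\cs(\theta_i-\theta_j)}{4w}.$$
\end{lem}
\begin{proof}
On this side $F(\pm t)=0$. Evaluate on the tangent vector with $du=1$ and $\tau=\mp1/t$. Then $\eta$ takes the value $F'(\pm t)$, and $\zeta$ takes the value $3F(\pm t)\mp tF'(\pm t)=\mp tF'(\pm t)$. On $\Gamma$ we have $e_0=-\frac{2n}3\eta$ and $4we_2=-\frac{2n^2}t\alpha_0$. So
$$4w\kappa=3n(\ve f_0/t\mp f_3).$$
Since $\sn(u-\theta_l)=\mp t/n$ and $\cs(u-\theta_l)=1/n$, the right side is
$$\pm3\big(\ve\sn(u-\theta_i)\sn(u-\theta_j)+\cs(u-\theta_i)\cs(u-\theta_j)\big)=\pm3\cs(\theta_i-\theta_j).\qedhere$$
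\end{proof}

\subsection{The extension}
\begin{prop}\label{extension}
Assume that, for some $\lambda>0$,
\begin{equation}\label{closing}
\cs(\theta_i-\theta_j)=\lambda m_l\qquad(l=1,2,3).
\end{equation}
Then the solution of Theorem \ref{solution} determines a $G$-invariant strict NK structure on $M_k$. The sphere $S_l$ is totally geodesic, of constant curvature $2+2\cs(\theta_i-\theta_j)$.
\end{prop}
\begin{proof}
\emph{Step 1: the identification of $\Delta$ with $\Sigma$.}
Let $\bn=\pm y_1/|y_1|$, and put
$$X_1=\langle y_2-y_3,\bn\rangle,\qquad X_2=|(y_2-y_3)\times\bn| .$$
Then $(X_1,X_2^2)$ are coordinates on $\Sigma$ near the midpoint of the side $p_1=0$. For a suitable sign of $\bn$, there is a diffeomorphism of manifolds with corners $\Delta\cong\Sigma$ such that:
\begin{itemize}
\item[--] the side of $\theta_l$ corresponds to $p_l=0$;
\item[--] it is real analytic near the vertices;
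\item[--] $X_1=nE$ and $X_2=V$ near $o$.
\end{itemize}
We fix one such diffeomorphism. Then $V^2/(p_1p_2p_3)$ is smooth and positive.

Choose the sign in \eqref{frame} so that $\langle y_2-y_3,\bn\times\bn_3\rangle<0$. Near $o$ we then have
$$\bn\times\bn_3+i\bn=e^{-i\chi}(\bn_1+i\bn_2).$$
Passing to the frame $(\bn\times\bn_3,\bn,\bn_3)$ replaces $\s_3$ by $\s_3+d\chi$ and $\s_1+i\s_2$ by $e^{-i\chi}(\s_1+i\s_2)$. So \eqref{omega} keeps its form if we use this frame together with the coordinate $s+\chi$. We shall do so near $o$.

\smallskip\noindent\emph{Step 2: the choice of $c$.}
By Lemma \ref{smoothforms}, the form $\s_0+\kappa\s_2$ is smooth over the open side $p_l=0$ if $cm_l=\kappa\nu$. By Lemma \ref{labels} and \eqref{closing}, on the side $u\pm v=\theta_l$ we have $\kappa\nu=\pm\nu\cdot3\lambda m_l/(4w)$.

At each vertex of $\Delta$, a side $u+v=\mathrm{const}$ meets a side $u-v=\mathrm{const}$. The sign $\nu$ also changes there, because $\bn_2$ is continuous and the two non-zero $y_j$ are opposite. Hence $\pm\nu$ is the same on all four sides of the rectangle, and a single constant $c$, with $|c|=3\lambda/(4w)$, works for all of them. The change of frame near $o$ multiplies both $\kappa$ and $\nu$ by $e^{i\chi}=\pm1$, so this constant works at $o$ too.

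\smallskip\noindent\emph{Step 3: smoothness over the open sides.}
Let $e=e_2-\kappa e_0$, with $\kappa$ now a constant. This form is invariant under the involution and vanishes along $\Gamma$. By Lemma \ref{double} and Whitney's theorem on even functions,
\begin{gather*}
\wh e_0=V\s_3+\phi_0,\qquad \wh e_1=r_0\s_3+r_1dV+V\phi_1,\\\wh e=r_2V\s_3+r_3VdV+V^2\phi_2 ,
\end{gather*}
where the $r_i$ are smooth functions and the $\phi_i$ are smooth $1$-forms on $\Delta$.

We have $\mathcal L_Ue=e_1$, so along $\Gamma$ we get $de=(r_2-r_1)\,dV\wedge ds$. But $de=3*e$ vanishes there. Hence $r_2-r_1=V^2r_4$ with $r_4$ smooth. Using $d(V\s_1)=dV\wedge\s_1-V\s_2\wedge\s_3$, we obtain
\begin{multline*}
\omega=(\s_0+\kappa\s_2)\wedge\wh e_0+r_0\,\s_1\wedge\s_3-r_1\,d(V\s_1)+V\s_1\wedge\phi_1\\
+r_4\,V^2\s_2\wedge V\s_3+r_3\,\s_2\wedge VdV+V^2\s_2\wedge\phi_2 .
\end{multline*}
Every term is smooth, by Lemma \ref{smoothforms} and Step 2.

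\smallskip\noindent\emph{Step 4: smoothness over the vertices.}
We work on $\St$, near a point with $z_l=0$. There $\delta_i,\delta_j$ are two complex members of a real analytic coordinate system, and $V^2/|\delta_i\delta_j|^2$ is analytic and positive.

The forms $V\s_1$, $V\s_3$, $V^2\s_2$ and $V^2\s_0$ are analytic. By the formulas of \S4, so are $\wh e_0$, $V\wh e_1$ and $\wh e_2$. Hence $|\delta_i\delta_j|^2\omega$ is analytic. Expand its coefficients in power series in $\delta_i,\bar\delta_i,\delta_j,\bar\delta_j$. By Step 3, these series are divisible by $\delta_i\bar\delta_i$ and by $\delta_j\bar\delta_j$. So $\omega$ is analytic.

\smallskip\noindent\emph{Step 5: conclusion.}
The last equation of \eqref{system} gives
$$\omega^3=\pm\tfrac12f_3n^3\,\s_0\wedge\s_1\wedge\s_2\wedge\s_3\wedge du\wedge dx .$$
Since $f_3\neq0$ on $\Delta$, Lemma \ref{smoothforms} (i) shows that $\omega$ is non-degenerate on $M_k$. Lemma \ref{dense} now gives the NK structure.

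The sphere $S_l$ is a component of the fixed set of $S^1$, so it is totally geodesic. It is an $\SU_2$-orbit, so it is round. The axis $\bn_3$ is orthogonal to the $y_j$, so by Proposition \ref{reduction} the radius is the value of $\ell$ at the corresponding vertex. There $v=\frac12|\theta_i-\theta_j|$, and the curvature is $4\cs^2v=2+2\cs(\theta_i-\theta_j)$.
\end{proof}

The local group $\bZ_{k_l}$ preserves the $\SU_3$-structure and fixes $S_l$. So it acts on the normal space through $\SU_2$, and the singularity is of type $A_{k_l-1}$.

\section{The NK structures on the weighted flag orbifolds}

We now prove Theorem \ref{main}. We are free to permute the $k_j$. Condition \eqref{closing} reads
\begin{equation}\label{abl}
\cs a=\lambda m_3,\qquad\cs b=\lambda m_2,\qquad\cs(a+b)=\lambda m_1 .
\end{equation}

\begin{proof}[Proof of (1)]
Let $k_1>k_2\ge k_3$ and $\ve=1$. Then $m_2\geq m_3>|m_1|$. For $0<\lambda\le1/m_2$, define $a,b\in[0,\frac\pi2[$ by the first two equations of \eqref{abl}. The function $\cos(a+b)-\lambda m_1$ tends to $-1$ as $\lambda\to0$. At $\lambda=1/m_2$ it equals $\lambda(m_3-m_1)>0$. So it has a zero with $a,b>0$. At this zero,
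$$2\cos(a+\tfrac b2)\cos\tfrac b2=\lambda k_2>0,\qquad 2\cos(b+\tfrac a2)\cos\tfrac a2=\lambda k_3>0,$$
which gives \eqref{range}. Now apply Proposition \ref{extension}.
\end{proof}

\begin{proof}[Proof of (2)]
Let $k_1<k_2\le k_3$ and $\ve=-1$. Then $m_1>m_2\geq m_3>0$. For $\lambda\ge1/m_3$, define $a,b\ge0$ by the first two equations of \eqref{abl}. At $\lambda=1/m_3$, the function $\cosh(a+b)-\lambda m_1$ equals $\lambda(m_2-m_1)<0$. It is at least $\lambda^2m_2m_3-\lambda m_1$, which is positive for large $\lambda$. So it has a zero with $a,b>0$, and Proposition \ref{extension} applies again.
\end{proof}

\begin{proof}[Proof of (3)]
The explicit expressions are \eqref{omega}, \eqref{metric} and those of Theorem \ref{solution}. In both cases some $k_j$ is at least $2$, so $M_k$ has singular points. An isometry maps singular spheres to singular spheres. By (1) and (2), $g_+$ and $g_-$ are therefore not isometric.

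The smooth part of $M_k$ is simply connected. Indeed, it is the quotient, by a connected torus acting freely, of the complement in $\SU_3$ of a submanifold of codimension four. The metric is Einstein, hence real analytic \cite{DK}. By \cite{No}, each local Killing field extends to the smooth part, and then across the singular set in uniformizing charts. If the metric were locally homogeneous, the compact isometry group of $M_k$ would have an open orbit, and so it would be transitive. This is impossible, since there are singular points.

Suppose that the holonomy of the cone is a proper subgroup of $\mathrm G_2$. By simple connectivity, the cone has a non-zero parallel $1$-form \cite{Br}. Its radial component is a function $\phi\not\equiv0$ on $M_k$ with $\nabla d\phi=-\phi g$. Near a point where $|\phi|$ is maximal, this equation forces the curvature to be constant and equal to $1$, as in Obata's theorem. By analyticity the same holds everywhere. But $S_3$ is totally geodesic, of curvature $2+2\cs a>2$.

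Finally, suppose that the structure is that of a twistor space. Its vertical distribution $\mathcal V$ is a complex line field, parallel for the canonical Hermitian connection, whose leaves have curvature $4$. There are only finitely many parallel complex line fields. Otherwise the holonomy algebra would lie in $\bR\cdot\mathrm{diag}(i,i,-2i)$, whereas the Ricci tensor of this connection is $4g$. So $\mathcal V$ is $G$-invariant.

At a point of $S_l$ the isotropy torus has three distinct weights. The weight lines are the tangent line of $S_l$ and the fixed lines of the isotropy circles of the two adjacent sides of $\Sigma$. The first cannot be $\mathcal V$, because the curvature of $S_l$ is not $4$. So each vertex of $\Sigma$ selects exactly one adjacent side, namely the one whose isotropy circle acts trivially on $\mathcal V$. This property is constant along a side, so a side selected at one end is also selected at the other. The three vertices would then be divided into pairs, a contradiction.
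\end{proof}

\end{document}
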